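\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\bo}{{\boldsymbol\omega}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\p}{\partial}

\title[Wiener's criterion for nonlocal Kolmogorov equations]
{Wiener's criterion for nonlocal Kolmogorov equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

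\begin{document}

\begin{abstract}
We characterize the regular boundary points for generalized Kolmogorov equations of order $\alpha\in(0,2)$. The drift is subject only to the Kalman condition, the jump measure may be singular, and the coefficients are merely measurable. As in the theorem of Littman, Stampacchia and Weinberger, the regular points do not depend on the coefficients. The level set test of Evans and Gariepy is false already for the fractional kinetic equation; the correct test involves capacities along broken characteristics. The proof rests on a sharp two-sided bound for the fundamental solution, which for zero drift settles a conjecture of Kassmann, Kim and Kumagai.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main theorem}\label{sec:intro}

Two classical theorems govern the boundary continuity of solutions of elliptic equations. Wiener \cite{Wie} identified the regular points for the Laplacian by a series of capacities. Littman, Stampacchia and Weinberger \cite{LSW} showed that the same points are regular for all uniformly elliptic operators in divergence form with bounded measurable coefficients. The first theorem was carried over to the heat equation by Evans and Gariepy \cite{EG}, whose test uses the level sets of the fundamental solution. Their result was extended to variable coefficients in \cite{GL,FGL}, see also \cite{JKL}, and recently by Garofalo \cite{Ga} to the hypoelliptic operators $\p_t-\tr(Q\nabla^2)-\langle Bx,\nabla\rangle$. The second theorem fails for these equations: by the test of Petrovski\u{\i} \cite{Pet}, multiplying the diffusion by a constant changes the regular points.

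In this paper we prove both theorems for Kolmogorov equations in which the diffusion is replaced by jumps. Let $0<\alpha<2$, let $\sigma$ be a finite positive measure on the unit sphere of $\Rn$, and put
\[
\nu(A)=\iint_{\R\times S^{n-1}}\one_A(\varrho\theta)\frac{d\varrho}{|\varrho|^{1+\alpha}}\,d\sigma(\theta),\qquad Q=\int\theta\theta^T\,d\sigma(\theta).
\]
Thus $\nu$ is an arbitrary symmetric $\alpha$-stable L\'evy measure. We consider
\begin{equation}\label{operator}
\cL u=\p_tu-\langle Bx,\nabla_xu\rangle-\mathrm{p.v.}\!\int\big(u(x+w,t)-u(x,t)\big)a(x,x+w,t)\,d\nu(w).
\end{equation}
Here $B$ is a real $n\times n$ matrix, $a$ is a Borel function with
\begin{equation}\label{elliptic}
\Lambda^{-1}\le a(x,y,t)=a(y,x,t)\le\Lambda,
\end{equation}
and we assume the Kalman condition
\begin{equation}\label{kalman}
\operatorname{rank}\,(Q,BQ,\dots,B^{n-1}Q)=n.
\end{equation}
The operator with $a\equiv1$ is denoted by $\cL_0$. The basic example is the fractional kinetic operator
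\begin{equation}\label{kinetic}
\p_t+v\cdot\nabla_x+(-\Delta_v)^{\alpha/2},\qquad (v,x)\in\R^d\times\R^d,
\end{equation}
which is the model for the Boltzmann equation without cutoff, see \cite{IS}. The class also contains chains of commutators of any length, and operators with singular jump measure such as $\p_t+\sum_i(-\p_{x_i}^2)^{\alpha/2}$.

For nonlocal elliptic equations with kernels comparable to $|w|^{-n-\alpha}$ a Wiener criterion is known, see \cite{KLL}. We are not aware of one for \eqref{kinetic}. The method of \cite{EG,GL,Ga} depends on a strengthened Harnack inequality, whereas for \eqref{kinetic} even the ordinary local Harnack inequality is false, as shown by Kassmann and Weidner \cite{KW}.

We now fix some notation. In Section~\ref{sec:kernel} we prove that $\cL$ has a fundamental solution $\Gamma(z;\zeta)$, $z=(x,t)$, $\zeta=(y,\tau)$, which is continuous for $t>\tau$; we set $\Gamma=0$ for $t\le\tau$. It is the transition density of a Feller process $Z$ in $\R^{n+1}$, whose time coordinate decreases with unit speed. We write $\PP_z$ for the law of $Z$ started at $z$. If $U\subset\R^{n+1}$ is a bounded open set and $f$ is bounded and continuous on $U^c$, the generalized solution of the Dirichlet problem is, as usual (cf.\ \cite{BH}),
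\[
H_f^U(z)=\EE_zf(Z_{\tau_U}),\qquad \tau_U=\inf\{s>0\mid Z_s\notin U\}.
\]

\begin{definition}
A point $z_0\in\p U$ is \emph{$\cL$-regular} if $H^U_f(z)\to f(z_0)$ as $U\ni z\to z_0$, for every such $f$.
\end{definition}

Let $\Gamma_0$ be the fundamental solution of $\cL_0$, and write $\Gamma_0\mu=\int\Gamma_0(\cdot\,;\zeta)\,d\mu(\zeta)$. The capacity of a compact set $A$ is
\[
\capa(A)=\sup\{\mu(A)\mid\mu\ge0,\ \operatorname{supp}\mu\subset A,\ \Gamma_0\mu\le1\text{ on }\R^{n+1}\}.
\]
For other sets we take the supremum over compact subsets. In the coordinates $\Rn=\R^{p_0}\oplus\dots\oplus\R^{p_r}$ adapted to \eqref{kalman}, see Section~\ref{sec:prelim}, let
\[
\Delta_t=\operatorname{diag}\big(t^{1/\alpha}I_{p_0},t^{1+1/\alpha}I_{p_1},\dots,t^{r+1/\alpha}I_{p_r}\big),\qquad V(t)=\det\Delta_t.
\]

\subsection{The Wiener-type criterion}
A \emph{jump} is a pair $\omega=(s,w)\in(0,\infty)\times\Rn$, and we measure sets of jumps by $dm=ds\,d\nu(w)$. We say that $\omega$ is \emph{active} at time $t$ if
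\[
s\le t\le|w|^\alpha,
\]
that is, if it has already occurred and is still large on the scale of $t$. Given $z_0=(x_0,t_0)$ and $n$ jumps $\bo=(\omega_1,\dots,\omega_n)$, the curve
\[
\gamma_\bo(t)=e^{tB}x_0+\sum_{s_i\le t}e^{(t-s_i)B}w_i
\]
is a broken characteristic of the drift. Let $I_k=[2^{-k-1},2^{-k}]$, $k\ge0$. Fix any $R\ge R_0$, where $R_0$ is the constant \eqref{R0} with $T=2$, and consider the following pieces of a tube around $\gamma_\bo$:
\[
T_k(\bo)=\big\{(\gamma_\bo(t)+\Delta_ty,\ t_0-t)\ \big|\ |y|\le R,\ t\in I_k,\ \text{all $\omega_i$ are active at $t$}\big\}.
\]
We form the ordinary Wiener sum of $U^c$ along the tube,
\begin{equation}\label{Wn}
W_n(\omega_1,\dots,\omega_n)=\sum_{k\ge0}\frac{\capa(T_k(\bo)\setminus U)}{V(2^{-k})},
\end{equation}
and integrate out the jumps one at a time, from the smallest to the largest:
\begin{equation}\label{Wj}
W_{j-1}(\omega_1,\dots,\omega_{j-1})=\int_{|w_j|\le|w_{j-1}|}\min\{1,W_j(\omega_1,\dots,\omega_j)\}\,dm(\omega_j).
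\end{equation}
Here $j=n,\dots,1$, and $|w_0|=1$. The outcome is a number $W_0\in[0,\infty]$.

\begin{theorem}[Wiener's criterion]\label{thm:wiener}
Assume \eqref{elliptic} and \eqref{kalman}. For a boundary point $z_0$ of a bounded open set $U\subset\R^{n+1}$, the following are equivalent:
\begin{itemize}
\item[(i)] $z_0$ is $\cL$-regular;
\item[(ii)] $z_0$ is $\cL_0$-regular;
\item[(iii)] $W_0=\infty$.
\end{itemize}
\end{theorem}

The equivalence of (i) and (ii) is the invariance theorem of \cite{LSW} for the class \eqref{operator}. Condition (iii) involves only the capacities of $U^c$ in explicit boxes. It is local, since the jumps with $|w_1|\ge\rho>0$ contribute a finite amount to $W_0$.

One might expect that the test of \cite{EG,Ga} could be used in place of (iii). This is not so.

\begin{theorem}[Failure of the level set test]\label{thm:failure}
Let $\cL_0$ be the operator \eqref{kinetic}, with $d\ge2$ and $0<\alpha<2$. There are a bounded open set $U$ and an irregular point $z_0\in\p U$ such that, for every $\rho_0>0$,
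\[
\int_0^{\rho_0}\frac{\capa\big(U^c\cap\{\Gamma_0(z_0;\cdot)\ge\rho^{-1}\}\big)}{\rho^2}\,d\rho=\infty.
\]
\end{theorem}

\subsection{The two-sided bound}
Our substitute for the Harnack inequality is the following description of $\Gamma$. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$.

\begin{theorem}[Two-sided bound]\label{thm:kernel}
Assume \eqref{elliptic} and \eqref{kalman}. Let $T>0$, and let $R\ge R_0$, with $R_0$ as in \eqref{R0}. For all $z_0=(x_0,t_0)$ and $\zeta=(y,t_0-t)$ with $0<t\le T$, we have $\Gamma(z_0;\zeta)\asymp\Gamma_0(z_0;\zeta)$, and
\begin{equation}\label{two-sided}
\Gamma(z_0;\zeta)\asymp\frac{m^{\otimes n}\big\{\bo\mid\text{all $\omega_i$ are active at $t$},\ |\Delta_t^{-1}(y-\gamma_\bo(t))|\le R\big\}}{V(t)}.
\end{equation}
The constants depend only on $\alpha,\sigma,B,\Lambda,T,R$.
\end{theorem}

For $B=0$ and time-independent coefficients, the relation $\Gamma\asymp\Gamma_0$ is due to Chen and Kumagai \cite{CK} when $\nu$ is isotropic, and to Kassmann, Kim and Kumagai \cite{KKK} when $\nu$ is carried by the coordinate axes. In \cite{KKK} it was conjectured for every nondegenerate stable measure, and Theorem~\ref{thm:kernel} proves this conjecture. For the constant coefficient operator \eqref{kinetic}, sharp bounds were found by Grube \cite{Gr} for $d=1$ and by Hou and Zhang \cite{HZ}. For kinetic equations with measurable coefficients, a weak Harnack inequality is proved in \cite{IS}, and Loher \cite{Lo} obtained a polynomial upper bound and an exponential lower bound for $\Gamma$. To our knowledge, matching bounds were not available in that case.

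\subsection{Description of the results}
The starting point is an elementary inequality, Lemma~\ref{lem:njumps}, modelled on the proof of Carath\'eodory's theorem on convex hulls: in $\Rn$, the convolution of $n+1$ power laws carried by lines is dominated by the convolutions of $n$ of them. Hence $n$ large jumps suffice to reach any point with the correct order of probability.

To exploit this we separate the large jumps from the small ones, as in Meyer's construction, cf.\ \cite{BGK}. Since $a$ may depend arbitrarily on time, prescribing the large jumps merely replaces $a$ by another admissible coefficient. It is therefore enough to estimate the kernel of the small jumps at time one. For this we adapt known tools: Nash's argument \cite{Na}, comparison with the constant coefficient equation as in \cite{PP}, exponential weights as in \cite{CKS,Co}, and the logarithmic transform as in \cite{GI}.

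By \eqref{two-sided}, the paths with exactly $n$ active jumps form a fixed fraction of the paths arriving at any given point. A last exit decomposition, cf.\ \cite{Ch}, shows that they also account for a fixed fraction of every hitting probability. Regularity thus becomes a question about $n$-tuples of points of a Poisson process, which we settle by a second moment computation. Iterated truncations like those in \eqref{Wj} also occur in the convergence criteria for multiple Poisson integrals of Kallenberg and Szulga \cite{KS}.

\subsection{Organization}
Section~\ref{sec:prelim} contains the preliminaries. In Section~\ref{sec:model} we study the model \eqref{kinetic} and prove Theorem~\ref{thm:failure}. Section~\ref{sec:kernel} is devoted to Theorem~\ref{thm:kernel}. Section~\ref{sec:potential} relates hitting probabilities to capacity, and Section~\ref{sec:wiener} completes the proof of Theorem~\ref{thm:wiener}.

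\section{Preliminaries}\label{sec:prelim}

We denote by $\BB$ the closed unit ball of $\Rn$. The positive constants $c,C$ depend only on $\alpha,\sigma,B,\Lambda,T,R$, unless otherwise stated.

\subsection{Canonical representation and intrinsic dilations}
Let $H_0=\operatorname{Range}Q$ and $H_{j+1}=H_j+BH_j$. The measure $\nu$ is carried by $H_0$. By \eqref{kalman} there is a first $r$ with $H_r=\Rn$. In an orthonormal basis adapted to this filtration, $\Rn=\R^{p_0}\oplus\dots\oplus\R^{p_r}$, the blocks $B_{ij}$ vanish for $i>j+1$, and the blocks $B_{j+1,j}$ are surjective; see \cite{LP} or \cite[Section~2]{Ga}. The matrix
\[
B_h=h\Delta_h^{-1}B\Delta_h
\]
has blocks $h^{1+j-i}B_{ij}$. It extends continuously to $h=0$, and $(Q,B_h)$ satisfies \eqref{kalman} for every $h\ge0$. Hence the Gramians $C_h=\int_0^1e^{-sB_h}Qe^{-sB_h^T}ds$ are uniformly positive definite for $0\le h\le T$. We put
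\begin{equation}\label{R0}
L=\sup\{\|e^{sB_h}\|\mid|s|\le1,\ 0\le h\le T\},\qquad R_0=L(2+3nL).
\end{equation}

Let $\mathcal M$ be the compact family of the matrix functions $M(t)=e^{-tB_h}$ and $M(t)=e^{-(1-t)B_h}$ on $[0,1]$, where $0\le h\le T$. Since
\[
\int_0^le^{-sB_h}Qe^{-sB_h^T}ds=l^{1-2/\alpha}\Delta_lC_{hl}\Delta_l,
\]
every $M\in\mathcal M$ satisfies
\begin{equation}\label{gramian}
\int_s^t\!\!\int\langle\xi,M(\tau)\theta\rangle^2\,d\sigma(\theta)\,d\tau\ge c(t-s)^{2r+1}|\xi|^2,\qquad0\le s<t\le1.
\end{equation}

\subsection{The moving frame}
Given $z_0=(x_0,t_0)$, we assign the coordinates $(y,t)$ to the point $(e^{tB}(x_0+y),t_0-t)$. \emph{From now on we work in these coordinates}, so that $z_0=0$ and $t$ is the elapsed time. The equation $\cL u=0$ becomes $\p_tu+\cA_tu=0$, where
\begin{equation}\label{generator}
\cA_tu(y)=\mathrm{p.v.}\!\int\big(u(y+M(t)w)-u(y)\big)\,a(y,y+M(t)w,t)\,d\nu(w),
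\end{equation}
$M(t)=e^{-tB}$, and the transformed coefficient, still called $a$, satisfies \eqref{elliptic}. The operators $\cA_t$ are symmetric with respect to Lebesgue measure. Their transition density $p(x,s;y,t)$, $s<t$, is related to $\Gamma$ by
\begin{equation}\label{Gamma-p}
\Gamma\big((x,s);(y,t)\big)=e^{-t\tr B}p(x,s;y,t).
\end{equation}
The substitution $(y,t)\to(\Delta_hy,ht)$ turns the problem on $[0,h]$ into a problem of the same form on $[0,1]$, with $M(t)=e^{-tB_h}\in\mathcal M$ and the same $\nu$ and $\Lambda$.

For a jump $\omega=(s,w)$ let $g(\omega)=M(s)w$, and let $g(\bo)=\sum_ig(\omega_i)$. With $D_t=e^{-tB}\Delta_t(R\BB)=\Delta_te^{-B_t}(R\BB)$ we have
\begin{gather}
T_k(\bo)=\{(y,t)\mid t\in I_k,\ \text{all $\omega_i$ are active at $t$},\ y\in g(\bo)+D_t\},\notag\\
\Delta_t(L^{-1}R\,\BB)\subset D_t\subset\Delta_t(LR\,\BB).\label{Dt}
\end{gather}

\subsection{The constant coefficient process}
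Let $\cN$ be a Poisson point process with intensity $m$. For $a\equiv1$ the process started at the origin is $Z_t=(Y_t,t)$, where
\[
Y_t=\sum_{\omega\in\cN,\ s\le t}g(\omega).
\]
Such sums are understood as limits of the sums over $|w|>\epsilon$. The number of jumps active at time $t$ is a Poisson variable with mean $\nu(|w|\ge1)$, independent of $t$. We shall use Mecke's formula \cite[Theorem~4.4]{LaP}: for measurable $f\ge0$,
\begin{equation}\label{mecke}
\EE\sum_{\substack{\omega_1,\dots,\omega_j\in\cN\\ \text{distinct}}}f(\omega_1,\dots,\omega_j;\cN)=\int\EE f\big(\omega_1,\dots,\omega_j;\cN\cup\{\omega_1,\dots,\omega_j\}\big)\,dm^{\otimes j}.
\end{equation}

\begin{lemma}\label{lem:model}
Let $M\in\mathcal M$, $0\le s<t\le1$ and $b>0$. The sum of $g(\omega)$ over the jumps of $\cN$ with time in $(s,t]$ and $|w|\le b$ has a strictly positive density $q^b_{s,t}(y)$, which is continuous in $(y,b,M)$. Moreover, $\|q^1_{s,t}\|_2^2\le C(t-s)^{-\kappa}$, where $\kappa=n(2r+1)/\alpha$.
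\end{lemma}

\begin{proof}
The characteristic function of the sum is $e^{-\Psi}$, where, by \eqref{gramian},
\[
\Psi(\xi)\ge c_b\int_s^t\!\!\int\min\big\{|\langle\xi,M\theta\rangle|^2,|\langle\xi,M\theta\rangle|^\alpha\big\}\,d\sigma\,d\tau\ge c_b'(t-s)^{2r+1}|\xi|^\alpha
\]
for $|\xi|\ge1$. Fourier inversion gives the continuity, the $L^2$ bound, and $q^b_{s,t}(0)>0$. Now $q^b_{s,t}$ is the convolution of $q^{b/2}_{s,t}$ with a symmetric compound Poisson law. The support of that law is a closed group which contains segments in $n$ independent directions, so it is $\Rn$. Hence $q^b_{s,t}>0$ everywhere.
\end{proof}

By scaling and compactness we obtain the following. If $0<t\le T$ and $t/4\le t'\le4t$, the sum of $g(\omega)$ over the jumps with $s\le t$ and $|w|^\alpha<t'$ has a density $q$ such that
\begin{equation}\label{small-lower}
q\ge c_\rho V(t)^{-1}\quad\text{on }\Delta_t(\rho\BB),\qquad\text{for every }\rho>0.
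\end{equation}

\subsection{Weak solutions}
In this subsection $M$ is any continuous matrix function, and $\nu$ may be replaced by its restriction to $\{|w|\le1\}$. Put
\[
\delta u(x,w,t)=u(x+M(t)w,t)-u(x,t),
\]
and let $(\cdot,\cdot)_\nu$ and $\|\cdot\|_\nu$ be the inner product and the norm of $L^2(dx\,d\nu(w))$. We say that $u$ has \emph{finite energy} if it is weakly continuous in time with values in $L^2(\Rn)$, and $\int\|\delta u\|_\nu^2\,dt<\infty$. A \emph{solution} of $\p_tu=\cA_tu$ is a function of finite energy which satisfies
\begin{equation}\label{weak}
\frac d{dt}\int u\varphi\,dx=-(G,\delta\varphi)_\nu\qquad\text{for all }\varphi\in H^1(\Rn),
\end{equation}
with $G=\frac12a\,\delta u$. Such identities are meant in integrated form.

\begin{lemma}\label{lem:weak}
\emph{(a)} Let $u$ have finite energy and satisfy \eqref{weak} for some $G\in L^2(dx\,d\nu\,dt)$. Then
\[
\frac d{dt}\int\Phi(u)\varphi\,dx=\int\Phi(u)\p_t\varphi\,dx-\big(G,\delta(\Phi'(u)\varphi)\big)_\nu
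\]
for $\Phi(u)=u^2$, $\varphi=1$. The same holds if $\Phi\in C^2$, $\Phi(0)=0$, $\Phi'$ and $\Phi''$ are bounded, and $\varphi,\nabla\varphi,\p_t\varphi$ are bounded in $L^2\cap L^\infty$.

\emph{(b)} For $f\in L^2$ there is a unique solution $u(t)=S_{s,t}f$ with $u(s)=f$. For each $t$ it is the weak limit of the solutions $S^\epsilon_{s,t}f$ obtained by deleting the jumps with $|w|<\epsilon$.
\end{lemma}

\begin{proof}
(a) Mollification in $x$ commutes with $\delta$. Hence the mollified functions $u_\eta$, $G_\eta$ satisfy \eqref{weak}, and $u_\eta$ is absolutely continuous with values in $L^2$, so the formula holds for them. As $\eta\to0$ we have $G_\eta\to G$ strongly, while $\delta(\Phi'(u_\eta)\varphi)$ is bounded in $L^2$ and converges weakly to $\delta(\Phi'(u)\varphi)$.

(b) Uniqueness follows from (a). After the deletion the generators are bounded on every $L^p$. The corresponding solutions $u^\epsilon$ are bounded in $L^\infty_tL^2_x$, and $\one_{|w|\ge\epsilon}\delta u^\epsilon$ is bounded in $L^2$. By \eqref{weak} they are weakly equicontinuous in time, and every weak limit point is a solution.
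\end{proof}

By (a), solutions are strongly continuous in $L^2$. By (b), $S_{s,t}$ is a positive contraction of every $L^p$, and $S^*_{s,t}$ is the solution operator of the time-reversed equation $\p_tu+\cA_tu=0$. The function $p$ in \eqref{Gamma-p} is by definition the kernel of these operators: $S_{s,t}f(y)=\int f(x)p(x,s;y,t)\,dx$.

\section{The fractional Kolmogorov model}\label{sec:model}

For the operator \eqref{kinetic} we have $g(s,w)=(w,sw)$. Thus $Y_t=(X_t,J_t)$, where $X$ is an isotropic stable process in $\R^d$ and $J_t=\int_0^ts\,dX_s$. With $\beta=1+1/\alpha$,
\[
\Delta_t(v,y)=(t^{1/\alpha}v,t^\beta y),\qquad V(t)=t^{d/\alpha+d\beta}.
\]
Suppose that a jump of unit size occurs before time $\epsilon$. This event has probability about $\epsilon$, and it can be read off from $Y_t$ for as long as $t^\beta\le\epsilon$. During that time the path crosses about $\log(1/\epsilon)$ dyadic levels of $\Gamma_0$, and the level set test counts the same event at each of them. We now make this precise.

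\begin{proof}[Proof of Theorem~\ref{thm:failure}]
For small $\epsilon>0$ let $\mathcal T$ be the set of the times $t=2^{-k}$ in $[\epsilon,\epsilon^{1/\beta}]$. Put $E_\epsilon=\bigcup_{t\in\mathcal T}\Sigma_t\times\{t\}$, where
\[
\Sigma_t=\{(v,y)\mid1\le|v|\le2,\ |y-sv|\le t^\beta\text{ for some }s\in[0,\epsilon]\}.
\]

\emph{The level set integral.} Lebesgue measure on a time slice has potential at most $1$. Hence
\[
\capa(\Sigma_t\times\{t\})\ge|\Sigma_t|\ge c\epsilon t^{\beta(d-1)}.
\]
Let $(v,y)\in\Sigma_t$, with $s$ as in the definition. The jumps $(s',w)$ with $s'\le t$, $|s'-s|\le t^\beta$ and $|w-v|\le t^{1/\alpha}$ are active at $t$, satisfy $|y-s'w|\le4t^\beta$, and have measure at least $ct^{\beta+d/\alpha}$. Considering the event that exactly one jump is active, and using \eqref{small-lower}, we find
\[
\Gamma_0(0;\cdot)\ge\lambda_t:=ct^{-\beta(d-1)}\quad\text{on }\Sigma_t\times\{t\}.
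\]
Since $d\ge2$, the intervals $(\lambda_t/2,\lambda_t)$, $t\in\mathcal T$, are disjoint, and
\begin{equation}\label{overcount}
\sum_{t\in\mathcal T}\int_{\lambda_t/2}^{\lambda_t}\capa\big(E_\epsilon\cap\{\Gamma_0(0;\cdot)\ge\lambda\}\big)\,d\lambda\ge c\epsilon\log\frac1\epsilon.
\end{equation}

\emph{The hitting probability.} We claim that $\PP_0(Z\text{ hits }E_\epsilon)\le C\epsilon$. Let $b=1/(2\beta\sqrt d)$, and let $X'$ be the part of $X$ made of the jumps with $|w|\le b$. If $Y_t\in\Sigma_t$, then $|X_t|\ge1$ and $|J_t|\le3\epsilon$. Hence one of the following occurs.
\begin{enumerate}
\item $|X'_t|\ge1$. Each coordinate of $X'_t$ satisfies $\EE e^{\pm\xi X'_{t,i}}\le\exp(Cte^{2b\xi})$ for $\xi>0$. Choosing $e^{2b\xi}=1/t$, we see that this case has probability at most $Ct^\beta$.
\item There is a jump with $|w|>b$ and $s\le6\epsilon/b$. This event does not depend on $t$ and has probability at most $C\epsilon$.
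\item $|J_t|\le3\epsilon$, and there is a jump with $|w|>b$ and $6\epsilon/b<s\le t$. By \eqref{mecke}, the probability is at most the expected $m$-measure of the set of such jumps with $|J_t+sw|\le3\epsilon$. This set is empty unless $|J_t|\ge3\epsilon$, and for each $w$ it confines $s$ to an interval of length $6\epsilon/b$. Since $t^{-\beta}J_t$ has a fixed stable law, we obtain the bound $C\epsilon(t^\beta/\epsilon)^\alpha$.
\end{enumerate}
Summing the first and third bounds over $t\in\mathcal T$ proves the claim.

\emph{Conclusion.} The dilations $(y,t)\mapsto(\Delta_hy,ht)$ preserve hitting probabilities, multiply capacity by $V(h)$, and divide $\Gamma_0(0;\cdot)$ by $V(h)$. Let $\epsilon_i=1/(i\log^2i)$, for large $i$. Let $E$ consist of the origin and of the dilates of $E_{\epsilon_i}$ by factors $h_i$, which decrease so fast that the corresponding ranges of $\lambda$ in \eqref{overcount} are disjoint and tend to infinity. Let $U$ be an open ball centered at the origin, with the compact set $E$ removed. Since $\sum\epsilon_i\log(1/\epsilon_i)=\infty$, the integral in the theorem diverges; take $\lambda=1/\rho$. Since $\sum\epsilon_i<\infty$, almost every path from the origin meets only finitely many of the dilates, and so $\tau_U>0$. By Lemma~\ref{lem:regular} below, the origin is irregular.
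\end{proof}

\section{The two-sided bound}\label{sec:kernel}

In this section we prove Theorem~\ref{thm:kernel}. By scaling, we work on $[0,1]$ with $M\in\mathcal M$ until the last subsection.

\subsection{Reduction to $n$ jumps}
Let $\psi(\varrho)=(1+|\varrho|)^{-1-\alpha}$. For $e\in\Rn$, let $\pi_e$ be the image of the measure $\psi(\varrho)\,d\varrho$ under the map $\varrho\mapsto\varrho e$.

\begin{lemma}\label{lem:njumps}
For all $e_1,\dots,e_{n+1}\in\Rn$,
\[
\pi_{e_1}*\dots*\pi_{e_{n+1}}\le2^{n(1+\alpha)}\|\psi\|_1\sum_{i=1}^{n+1}\ \mathop{\ast}_{j\ne i}\pi_{e_j}.
\]
\end{lemma}

\begin{proof}
Choose a nontrivial relation $\sum_jc_je_j=0$. For each $i$ with $c_i\neq0$, let $\Omega_i$ be the set of $\varrho\in\R^{n+1}$ such that $|\varrho_i/c_i|\le|\varrho_j/c_j|$ whenever $c_j\ne0$. These sets cover $\R^{n+1}$. On $\Omega_i$ we keep $\varrho_i$ and substitute
\[
\varrho_j'=\varrho_j-\varrho_ic_j/c_i,\qquad j\ne i.
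\]
The Jacobian is $1$, and $\sum_j\varrho_je_j=\sum_{j\ne i}\varrho'_je_j$. Moreover $|\varrho'_j|\le2|\varrho_j|$, so that $\psi(\varrho_j)\le2^{1+\alpha}\psi(\varrho_j')$. Integrating out $\varrho_i$, we obtain for $f\ge0$
\[
\int_{\Omega_i}f\Big(\sum_j\varrho_je_j\Big)\prod_j\psi(\varrho_j)\,d\varrho\le2^{n(1+\alpha)}\|\psi\|_1\int_{\Rn}f\Big(\sum_{j\ne i}\varrho'_je_j\Big)\prod_{j\ne i}\psi(\varrho'_j)\,d\varrho'.\qedhere
\]
\end{proof}

Let $\pi=\int_0^1\!\int\pi_{M(t)\theta}\,d\sigma(\theta)\,dt$, and let $\Pi$ be the image under $g$ of the restriction of $m$ to $\{s\le1,\ |w|>1\}$. Both are finite symmetric measures.

\begin{lemma}\label{lem:convolution}
For every $N\ge0$,
\[
e^{-|\cdot|}*\Pi^{*N}\le C^{N+1}\,\one_{(1+3nL)\BB}*\Pi^{*n}.
\]
\end{lemma}

\begin{proof}
Clearly $\Pi\le2^{1+\alpha}\pi$, and Lemma~\ref{lem:njumps} gives $\pi^{*(n+1)}\le C\pi^{*n}$. The integral of $\det(M(t_1)\theta_1,\dots,M(t_n)\theta_n)^2$ over all $(t_i,\theta_i)$ equals $n!\det\int_0^1MQM^Tdt$, which is at least $c$ by \eqref{gramian}. The integrand is bounded, and so it exceeds a positive constant on a set of measure at least $c$. For such $(t_i,\theta_i)$ the convolution of the measures $\pi_{M(t_i)\theta_i}$ has density at least $c(1+|x|)^{-n(1+\alpha)}$. Hence $e^{-|\cdot|}\le C\one_\BB*\pi^{*n}$, and
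\[
e^{-|\cdot|}*\Pi^{*N}\le C^{N+1}\one_\BB*\pi^{*(n+N)}\le C_1^{N+1}\one_\BB*\pi^{*n}.
\]
Finally, $\one_{\rho\BB}*\pi\le C\one_{(\rho+3L)\BB}*\Pi$ for every $\rho>0$. Indeed, the part $|\varrho|>1$ of $\pi$ is at most $\Pi$. The part $|\varrho|\le1$ contributes at most $C\one_{(\rho+L)\BB}$, which is dominated by the contribution of the jumps with $1<|w|<2$ to the right side. We apply this inequality $n$ times.
\end{proof}

\subsection{The small jumps: upper bound}
In this subsection and the next, $\nu$ is restricted to $\{|w|\le1\}$. We write $x'=x+M(t)w$, so that $|x'-x|\le L|w|\le L$.

\begin{lemma}\label{lem:upper}
The operator $S_{s,t}$ preserves mass, and it has a kernel which satisfies
\[
q(x,s;y,t)\le C(t-s)^{-\kappa}e^{-|x-y|}\qquad\text{for a.e. }(x,y).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the unweighted bound.} Let $u$ be a solution with datum $f\in L^1\cap L^2$. Given two times $\tau<\tau'$, let $u_0$ be the solution for $a\equiv1$ with $u_0(\tau)=u(\tau)$. The function $v=u-u_0$ satisfies \eqref{weak} with $2G=\delta v+(a-1)\delta u$. By Lemma~\ref{lem:weak}(a), applied first to $v$ and then to $u$,
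\[
\|v(\tau')\|_2^2\le\frac{\Lambda^2}4\int_\tau^{\tau'}\|\delta u\|_\nu^2\,dt\le\frac{\Lambda^3}4\big(\|u(\tau)\|_2^2-\|u(\tau')\|_2^2\big).
\]
By Lemma~\ref{lem:model}, $\|u_0(\tau')\|_2^2\le C(\tau'-\tau)^{-\kappa}\|f\|_1^2$. Hence, with $\vartheta=\Lambda^3/(2+\Lambda^3)<1$,
\[
\|u(\tau')\|_2^2\le\vartheta\|u(\tau)\|_2^2+C(\tau'-\tau)^{-\kappa}\|f\|_1^2.
\]
We iterate this along the times $s+(t-s)/j$, $j\ge1$. Since $\sum_j\vartheta^j(j(j+1))^\kappa<\infty$, we obtain $\|S_{s,t}\|_{1\to2}\le C(t-s)^{-\kappa/2}$. The family $\mathcal M$ is invariant under time reversal, so the same bound holds for $S^*_{s,t}$. Therefore
\begin{equation}\label{nash}
\|S_{s,t}\|_{1\to\infty}\le C(t-s)^{-\kappa}.
\end{equation}

\emph{Step 2: weights.} For a bounded function $\phi$ with Lipschitz constant at most $2$, put $S^\phi=e^\phi Se^{-\phi}$. We claim that
\begin{equation}\label{weighted}
\|S^\phi_{s,t}\|_{p\to p}\le e^{Cp(t-s)},\qquad2\le p<\infty.
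\end{equation}
It suffices to prove this for $S^\epsilon$, uniformly in $\epsilon$, and for nonnegative data. With $v=e^\phi u$,
\[
\frac d{dt}\int v^p\,dx=-\frac p2\iint_{|w|\ge\epsilon}\delta(e^{-\phi}v)\,\delta(e^\phi v^{p-1})\,a\,d\nu\,dx.
\]
Let $b=\delta\phi$ and $v(x')/v(x)=e^{2\ell}$. Then
\[
\delta(e^{-\phi}v)\,\delta(e^\phi v^{p-1})=\big(v(x)^p+v(x')^p\big)\Big(1-\frac{\cosh((p-2)\ell+b)}{\cosh p\ell}\Big).
\]
If $|b|\le2|\ell|$, the quotient is at most $1$. Otherwise it is at most
\[
\cosh b+\tanh(p|\ell|)\sinh|b|\le1+Cpb^2.
\]
Thus the left side is at least $-Cp|w|^2(v(x)^p+v(x')^p)$, and by continuity this remains true where $v$ vanishes. It follows that $\frac d{dt}\int v^p\le Cp^2\int v^p$, which proves \eqref{weighted}.

Taking $p=2$ and $\phi=\min\{|x|,K\}$, with $K\to\infty$, we find
\begin{equation}\label{tight}
\|e^{|x|}S^\epsilon_{s,t}f\|_2\le C\|e^{|x|}f\|_2.
\end{equation}
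Hence no mass escapes to infinity as $\epsilon\to0$. Since $S^\epsilon_{s,t}$ preserves mass, so does $S_{s,t}$.

\emph{Step 3: iteration.} Let $\phi$ be bounded and $1$-Lipschitz, and let $f\ge0$. The Cauchy--Schwarz inequality gives $(S^\phi f)^2\le S^{2\phi}f\cdot Sf$, and Jensen's inequality gives $(Sf)^p\le S(f^p)$. By \eqref{nash} and \eqref{weighted}, on a time interval of length $h$,
\[
\|S^\phi\|_{p\to2p}\le e^{Cph}(Ch^{-\kappa})^{1/(2p)}.
\]
We use this on consecutive intervals, with $p=2^j$ and $h=3\cdot4^{-j}(t-s)$, $j\ge1$. The product of the bounds converges, and so $\|S^\phi_{s,t}\|_{2\to\infty}\le C(t-s)^{-\kappa/2}$. By duality and composition, $\|S^\phi_{s,t}\|_{1\to\infty}\le C(t-s)^{-\kappa}$. It remains to let $\phi$ range over the functions $\min\{|\cdot-x_1|,K\}$ with $x_1$ and $K$ rational.
\end{proof}

\subsection{The small jumps: lower bound}

\begin{lemma}\label{lem:lower}
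For every $\rho\ge1$ there is $c_\rho>0$ such that $q(x,0;y,1)\ge c_\rho$ for a.e.\ $(x,y)$ with $|x-y|\le\rho$.
\end{lemma}

\begin{proof}
In this proof the constants also depend on $\rho$. Let $f$ be a bounded probability density supported in $2\rho\BB$, and let $u(t)=S_{0,t}f$. We claim that there is $\epsilon>0$, independent of $f$, $a$ and $M$, such that
\begin{equation}\label{claim}
A=\{x\in\BB\mid u(x,\tfrac12)<\epsilon\}\quad\text{satisfies}\quad|A|<\tfrac14|\BB|.
\end{equation}
The same then holds for $S^*_{1/2,1}\tilde f$, for any other such density $\tilde f$. Hence $\int\tilde f\,S_{0,1}f\ge\epsilon^2|\BB|/2$. Since \eqref{elliptic} is invariant under translations, this proves the lemma.

By Lemma~\ref{lem:upper}, $u$ has mass one and $u\le Ce^{-|x|}$ for $\frac14\le t\le\frac12$. Hence there are $c_1,\rho_1>0$ such that $u(\cdot,\frac14)\ge c_1$ on a subset of $\rho_1\BB$ of measure at least $c_1$. For $0<\epsilon<1/e$ put $F=\log(1+u/\epsilon)$. For any function $\varphi$,
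\begin{equation}\label{log}
-\delta u\ \delta\Big(\frac\varphi{u+\epsilon}\Big)=\varphi(x)(e^{\delta F}-1)+\varphi(x')(e^{-\delta F}-1).
\end{equation}

First take $\varphi=e^{-2|x|}$, and let $b=|x'|-|x|$. The right side of \eqref{log} equals
\[
2e^{-|x|-|x'|}\big(\cosh(\delta F+b)-\cosh b\big)\ge e^{-2|x|}\big(c(\delta F)^2-C|w|^2\big).
\]
Since $0\le F\le C\log(1/\epsilon)$, Lemma~\ref{lem:weak}(a) gives
\begin{equation}\label{log-energy}
\int_{1/4}^{1/2}\|e^{-|x|}\delta F\|_\nu^2\,dt\le C\log\frac1\epsilon.
\end{equation}

Next let $\chi\in C_c^\infty(\BB)$, $0\le\chi\le1$, and take $\varphi(t)=q^1_{t,1/2}*\chi$. This function solves the backward equation with $a\equiv1$, and it decays, with its derivatives, faster than any exponential. For $v=e^{|x|}\varphi$ we have
\[
\delta\varphi\ \delta(e^{2|x|}\varphi)=(\delta v)^2-2(\cosh b-1)v(x)v(x'),
\]
and so $\frac d{dt}\|v\|_2^2\ge\|\delta v\|_\nu^2-C\|v\|_2^2$. Also $e^{|x|}|\delta\varphi|\le|\delta v|+C|w|v(x')$. Integrating backward from $t=\frac12$, we obtain
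\begin{equation}\label{test-energy}
\int_{1/4}^{1/2}\|e^{|x|}\delta\varphi\|_\nu^2\,dt\le C.
\end{equation}
Since $\varphi\ge0$, the right side of \eqref{log} is at least $-\delta F\,\delta\varphi$. Hence, by Lemma~\ref{lem:weak}(a),
\[
\frac d{dt}\int F\varphi\,dx\ge\frac12\big((1-a)\delta F,\delta\varphi\big)_\nu.
\]
Together with \eqref{log-energy} and \eqref{test-energy}, this yields
\[
\int F(x,\tfrac12)\chi\,dx\ge\int F(x,\tfrac14)\,(q^1_{1/4,1/2}*\chi)\,dx-C\sqrt{\log(1/\epsilon)}.
\]
By approximation we may take $\chi=\one_A$. If $|A|\ge|\BB|/4$, Lemma~\ref{lem:model} gives $q^1_{1/4,1/2}*\chi\ge c$ on $\rho_1\BB$, and therefore
\[
|\BB|\log2\ge c\log(1+c_1/\epsilon)-C\sqrt{\log(1/\epsilon)}.
\]
This is false for small $\epsilon$, and \eqref{claim} follows.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
\emph{Step 1: the large jumps.} Now $S$ refers to the full measure $\nu$. Let $S^\flat[a]$ be the solution operator of the small jumps with coefficient $a$, and $\cA^\flat_t$ its generator. Put
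\[
\Theta_yu=u(\cdot-y),\qquad\mathcal J_t=\int_{|w|>1}\Theta_{M(t)w}\,d\nu(w),\qquad b=\Lambda\nu(|w|>1).
\]
We first delete the jumps with $|w|<\epsilon$. All generators are then bounded, and on nonnegative functions
\[
\cA_t^\flat+\Lambda^{-1}\mathcal J_t-b\le\cA_t\le\cA_t^\flat+\Lambda\mathcal J_t.
\]
Iterating Duhamel's formula, we obtain
\begin{equation}\label{dyson}
e^{-b}\sum_{N\ge0}\Lambda^{-N}K_N\le S_{0,1}\le\sum_{N\ge0}\Lambda^NK_N,
\end{equation}
where $K_N$ is the $m^{\otimes N}$-integral, over $s_1<\dots<s_N<1$ and $|w_i|>1$, of
\[
S^\flat_{s_N,1}[a]\,\Theta_{g(\omega_N)}\cdots S^\flat_{s_1,s_2}[a]\,\Theta_{g(\omega_1)}S^\flat_{0,s_1}[a].
\]
Moving all the translations to the left, we see that this product equals
\[
\Theta_{g(\omega_1)+\dots+g(\omega_N)}\,S^\flat_{0,1}[\tilde a],
\]
where
\[
\tilde a(x,y,t)=a\Big(x+\sum_{s_i\le t}g(\omega_i),\ y+\sum_{s_i\le t}g(\omega_i),\ t\Big).
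\]
The coefficient $\tilde a$ again satisfies \eqref{elliptic}. In this form \eqref{dyson} passes to the limit $\epsilon\to0$, by Lemma~\ref{lem:weak}(b) and dominated convergence. By \eqref{dyson} and \eqref{tight} no mass is lost in the limit, so $S$ preserves mass. The same holds for $S^*$.

We now apply Lemmas~\ref{lem:upper} and~\ref{lem:lower} to $S^\flat[\tilde a]$, keeping only the term $N=n$ in the lower bound. It follows that $S_{0,1}$ has a kernel, and that for every $\rho\ge1$ and a.e.\ $(x,y)$
\[
c_\rho(\one_{\rho\BB}*\Pi^{*n})(y-x)\le p(x,0;y,1)\le C\sum_{N\ge0}\frac{\Lambda^N}{N!}(e^{-|\cdot|}*\Pi^{*N})(y-x).
\]
By Lemma~\ref{lem:convolution}, for each fixed $\rho\ge1+3nL$,
\begin{equation}\label{unit}
p(x,0;y,1)\asymp\Pi^{*n}(y-x+\rho\BB)\ge ce^{-|y-x|}\qquad\text{a.e.}
\end{equation}

\emph{Step 2: return to the original scale.} Let again $M(t)=e^{-tB}$, and $0\le s<t\le T$. The measure $\Pi^{*n}$ is finite and gives mass at most $C\rho^{-\alpha}$ to $\{|y|>\rho\}$. We apply \eqref{unit}, rescaled, in the moving frame based at time $s$, where the normalized displacement is $\Delta_{t-s}^{-1}e^{sB}(y-x)$. We obtain
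\begin{equation}\label{diag}
p(x,s;y,t)\le CV(t-s)^{-1},
\end{equation}
and, for every $\eta>0$, uniformly as $t-s\to0$,
\begin{equation}\label{concentration}
\int_{|x-y|>\eta}p(x,s;y,t)\,dy\to0,\qquad\int_{|x-y|>\eta}p(x,s;y,t)\,dx\to0.
\end{equation}
If $s\le t/2$, the normalized displacement is comparable in norm to $\Delta_t^{-1}(y-x)$. In that case, for all $\rho>0$,
\begin{equation}\label{near-tail}
\begin{gathered}
p(x,s;y,t)\ge c_\rho V(t)^{-1}\quad\text{if }|\Delta_t^{-1}(y-x)|\le\rho,\\
\int_{|\Delta_t^{-1}(y-x)|>\rho}p(x,s;y,t)\,dy\le C\rho^{-\alpha}.
\end{gathered}
\end{equation}

\emph{Step 3: continuity.} Let $|f|\le1$ and $u(\cdot,s)=S^*_{s,t}f$. For $h\le t/2$ let $o(h)$ be the oscillation of $u$ on $\Delta_h\BB\times[0,h]$, with essential bounds taken on each time slice. For $h>t/2$ put $o(h)=2$. If $h\le t/2$ and $(x,s)$ is in this box, then $u(x,s)$ is the mean of $u(\cdot,2h)$ with respect to the probability density $p(x,s;\cdot,2h)$. By \eqref{near-tail}, these densities have a common part of mass $c$, and they give mass at most $C/K$ to the complement of $\Delta_{Kh}\BB$. Hence, for every $K\ge2$,
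\[
o(h)\le(1-c)\,o(Kh)+C\sum_{j\ge1}K^{-j}o(K^{j+1}h).
\]
Choose $K$ large, and then $\beta>0$ small, so that $(1-c)K^\beta+C\sum_{j\ge1}K^{-j+(j+1)\beta}\le1$. By induction, $o(K^{-i}t)\le2K^{-i\beta}$.

The base point of the frame is arbitrary, and the estimate is uniform in $f$. Therefore $(x,s)\mapsto p(x,s;\cdot,t)$ has a version which is locally H\"older continuous for $s<t$, with values in $L^1$. By time reversal the same holds for $(y,t)\mapsto p(\cdot,s;y,t)$. For $s<s'<t'<t$,
\[
p(x,s;y,t)=\iint p(x,s;x',s')\,p(x',s';y',t')\,p(y',t';y,t)\,dx'dy',
\]
and the middle factor is bounded. This gives a jointly continuous version of $p$, which satisfies the Chapman--Kolmogorov equation and \eqref{diag}--\eqref{near-tail} everywhere. In view of \eqref{concentration}, it defines a Feller process in space-time.

For this version \eqref{unit} holds everywhere if $\rho\ge2+3nL$, as one sees by using the radii $\rho\pm1$ at nearby points. By scaling, \eqref{Gamma-p} and \eqref{Dt}, this is \eqref{two-sided}. The right side of \eqref{two-sided} does not depend on $a$, and so $\Gamma\asymp\Gamma_0$.
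\end{proof}

\section{Potential-theoretic estimates}\label{sec:potential}

From now on $T=2$. We use the standard properties of Feller processes, see \cite[Chapter~I]{BG}: right continuity of paths, the strong Markov property, Blumenthal's zero-one law and quasi-left continuity. The last of these implies that, if $A$ is compact, $z\notin A$, and $A^\epsilon$ is the open $\epsilon$-neighbourhood of $A$, then
\begin{equation}\label{outer}
\PP_z(Z\text{ hits }A^\epsilon)\downarrow\PP_z(Z\text{ hits }A)\qquad(\epsilon\downarrow0).
\end{equation}
The first two lemmas below are classical in nature. We include the proofs, since $\Gamma$ need not be locally bounded away from its pole.

\subsection{Regularity, hitting probabilities and capacity}

\begin{lemma}\label{lem:regular}
The point $0\in\p U$ is $\cL$-regular if and only if $\PP_0(\tau_U=0)>0$, and in that case this probability is $1$.
\end{lemma}

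\begin{proof}
The probability is $0$ or $1$ by Blumenthal's law. Suppose that it is $1$, and let $h,\epsilon>0$. There is $h'\in(0,h)$ such that, with $\PP_0$-probability greater than $1-\epsilon$, the process visits $U^c\cap\{h'<t<h\}$. The $\PP_z$-probability of this event is the integral of a bounded function against $p(z;\cdot,h')$, and so it is continuous at $z=0$. Hence $\PP_z(\tau_U>2h)\to0$ as $z\to0$. For a Feller process, $\sup_{s\le2h}|Z_s-z|\to0$ in probability as $h\to0$, locally uniformly in $z$. It follows that $H^U_f(z)\to f(0)$.

Suppose now that $\tau_U>0$ almost surely, and let $f(\zeta)=\min\{1,|\zeta|\}$. As $s\downarrow0$,
\[
\EE_0\big[H^U_f(Z_s);\,s<\tau_U\big]=\EE_0\big[f(Z_{\tau_U});\,s<\tau_U\big]\to\EE_0f(Z_{\tau_U})>0.
\]
If the origin were regular, the left side would tend to $f(0)=0$.
\end{proof}

\begin{lemma}\label{lem:equilibrium}
Let $z=(x,s)$, and let $A\subset\{t>s\}$ be compact. Then
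\[
\PP_z(Z\text{ hits }A)=\sup\{\Gamma\mu(z)\mid\mu\ge0,\ \operatorname{supp}\mu\subset A,\ \Gamma\mu\le1\}.
\]
\end{lemma}

\begin{proof}
The factor in \eqref{Gamma-p} can be absorbed into $\mu$, so we may replace $\Gamma$ by $p$. Let $\tau$ be the time coordinate at which $Z$ first enters $A^\epsilon$, and index the process by its time coordinate. For $\zeta=(y,t)\in A$ and $s<t'<t$, optional stopping gives
\[
p(z;\zeta)=\EE_z[p(Z_\tau;\zeta);\tau\le t']+\EE_z[p(Z_{t'};\zeta);\tau>t'].
\]
The last term is at most the integral of $p(z;x',t')p(x',t';\zeta)$ over $\{x'\mid(x',t')\notin A^\epsilon\}$. By \eqref{diag} and \eqref{concentration}, it tends to zero as $t'\uparrow t$. Integrating against an admissible $\mu$, we find $p\mu(z)\le\PP_z(\tau<\infty)$. By \eqref{outer}, this gives one inequality.

Conversely, for a finite set of times $\mathcal T$ consider the measure
\[
\sum_{t\in\mathcal T}\one_{A^\epsilon}(y,t)\,\PP_{(y,t)}\big(Z\notin A^\epsilon\text{ at all later times of }\mathcal T\big)\,dy\otimes\delta_t.
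\]
Its potential at any point is the probability of visiting $A^\epsilon$ at some later time of $\mathcal T$, and so it is at most $1$. By right continuity of the paths, we can choose such measures $\mu_i$, with $\epsilon_i\to0$, so that $\liminf p\mu_i(z)\ge\PP_z(Z\text{ hits }A)$. The function $p(z;\cdot)$ is positive and continuous near $A$. Hence the masses are bounded, a subsequence converges weakly to a measure $\mu$ on $A$, and $p\mu(z)\ge\PP_z(Z\text{ hits }A)$. Since $p$ is lower semicontinuous, $p\mu\le1$.
\end{proof}

The same weak limit argument shows that $\capa$ is finite on compact sets and continuous along decreasing sequences of them. In particular, the terms of \eqref{Wn} are upper semicontinuous in $\bo$, and the functions $W_j$ are measurable.

\subsection{Selection of paths}
In this subsection $a\equiv1$. By Lemma~\ref{lem:equilibrium} and \eqref{diag}, for every compact set $A\subset\Rn\times I_k$,
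\begin{equation}\label{hit-upper}
\PP_{(x,s)}(Z\text{ hits }A)\le C\,\frac{\capa(A)}{V(2^{-k})},\qquad x\in\Rn,\quad0\le s\le2^{-k-2}.
\end{equation}

\begin{lemma}[Last visit]\label{lem:last}
Let $O\subset\{t>0\}$ be open. For each $t$ let $G_t$ be an event determined by the jumps up to time $t$, such that $\PP_0(G_t\mid Y_t)\ge c_0$ on $\{Z_t\in O\}$. Then
\[
\PP_0\big(\text{for some rational $t$, $Z_t\in O$ and $G_t$ occurs}\big)\ge c_0\,\PP_0(Z\text{ hits }O).
\]
\end{lemma}

\begin{proof}
Let $\mathcal T$ be a finite set of times, and let $E_t$ be the event that $t$ is the last time of $\mathcal T$ at which $Z\in O$. This event depends only on $Y_t$ and on the jumps after time $t$. Hence $\PP_0(G_t\cap E_t)\ge c_0\PP_0(E_t)$. We sum over $t\in\mathcal T$, let $\mathcal T$ increase to the positive rationals, and use right continuity.
\end{proof}

Let
\[
\mathcal X_k=\{(s,w)\mid s\le2^{-k},\ |w|^\alpha\ge2^{-k-1}\}.
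\]
This set contains every jump which is active at some time of $I_k$, and $m(\mathcal X_k)$ does not depend on $k$.

\begin{lemma}\label{lem:selection}
\emph{(a)} Let $O\subset\{0<t<1\}$ be open. With probability at least $c\,\PP_0(Z\text{ hits }O)$, there are $k\ge0$ and distinct $\omega_1,\dots,\omega_n\in\cN$ such that $Z$ hits $O\cap T_k(\bo)$.

\emph{(b)} For every compact set $A\subset\{(y,t)\mid t\in I_k,\ y\in D_t\}$,
\[
\PP_0(\cN\cap\mathcal X_k=\varnothing,\ Z\text{ hits }A)\ge c\,\frac{\capa(A)}{V(2^{-k})}.
\]
\end{lemma}

\begin{proof}
(a) Let $G_t$ be the event that exactly $n$ jumps $\bo$ are active at time $t$, and $Y_t-g(\bo)\in D_t$. The active jumps are independent of the others. By \eqref{small-lower}, the density of $Y_t$ restricted to $G_t$ is at least
\[
cV(t)^{-1}\,m^{\otimes n}\{\bo\mid\text{all $\omega_i$ are active at $t$},\ y\in g(\bo)+D_t\}.
\]
By Theorem~\ref{thm:kernel}, this is at least $c\,p(0;y,t)$. Thus Lemma~\ref{lem:last} applies.

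(b) Let $Z'$ be the process built from the jumps with $|w|^\alpha<2^{-k-1}$, and let $G_t$ be the event that no other jump occurs up to time $t$. By \eqref{small-lower} and \eqref{diag}, the hypothesis of Lemma~\ref{lem:last} holds for $O=A^\epsilon$ and small $\epsilon$. On $G_t$ we have $Z_t=Z'_t$. Letting $\epsilon\to0$, and using \eqref{outer} for the Feller process $Z'$, we obtain
\[
\PP_0(Z'\text{ hits }A)\ge c\,\PP_0(Z\text{ hits }A)\ge c'\capa(A)/V(2^{-k}).
\]
The last inequality follows from Lemma~\ref{lem:equilibrium} and \eqref{near-tail}. Finally, the event $\cN\cap\mathcal X_k=\varnothing$ has a fixed positive probability, it is independent of $Z'$, and on it $Z=Z'$ up to time $2^{-k}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:wiener}}\label{sec:wiener}

\begin{proof}[Proof of Theorem~\ref{thm:wiener}]
We use the moving frame based at $z_0$.

\smallskip\noindent
\emph{Independence of the coefficients.}
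Let $\mu$ be supported in a compact set $A\subset\{0<t\le1\}$. By the Chapman--Kolmogorov equation, a bound for its potential on $\{0\le t\le1\}$ holds everywhere. Theorem~\ref{thm:kernel} and Lemma~\ref{lem:equilibrium} therefore show that the probabilities of hitting $A$ from the origin for $\cL$ and for $\cL_0$ are comparable, with constants independent of $A$. We let $A$ increase to $U^c\cap\{0<t\le h\}$, and then let $h\to0$. The two probabilities of $\{\tau_U=0\}$ are thus comparable, and by Lemma~\ref{lem:regular} conditions (i) and (ii) are equivalent.

In the rest of the proof $a\equiv1$. All tuples of jumps are ordered by decreasing $|w_i|$; almost surely no two jumps of $\cN$ have the same size. We write
\[
c_k(\bo)=\capa(T_k(\bo)\setminus U)/V(2^{-k}).
\]
Adding the jumps $\bo$ to $\cN$ replaces $Y_t$ by $Y_t+g(\bo)$ at all the times which occur in $T_k(\bo)$. We also note that capacity is invariant under translations in $y$.

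\smallskip\noindent
\emph{Convergence implies irregularity.}
Assume that $W_0<\infty$. For $0<\rho\le1$ put
\[
e(\rho)=\int_{|w_1|\le\rho}\min\{1,W_1\}\,dm,
\]
so that $e(\rho)\to0$ as $\rho\to0$. Among the tuples with $|w_1|\le\rho$, call $(\omega_1,\dots,\omega_j)$ \emph{saturated} if $W_1,\dots,W_{j-1}<1\le W_j$, and call an $n$-tuple \emph{unsaturated} if $W_1,\dots,W_n<1$. Unfolding the recursion \eqref{Wj}, we obtain
\begin{equation}\label{unfold}
e(\rho)=\sum_{j=1}^nm^{\otimes j}\{\text{saturated $j$-tuples}\}+\int_{\text{unsaturated}}\sum_kc_k\,dm^{\otimes n}.
\end{equation}

Let $h<1/2$, and let $A\subset U^c\cap\{0<t\le h\}$ be compact. We apply Lemma~\ref{lem:selection}(a) to $O=A^\epsilon$, with $\epsilon$ small. On the event described there, one of the following holds:
\begin{enumerate}
\item $\cN$ contains a jump with $s\le2h$ and $|w|>\rho$;
\item $\cN$ contains a saturated tuple;
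\item $\cN$ contains an unsaturated tuple $\bo$ such that $Z$ hits $\overline{A^\epsilon}\cap T_k(\bo)$ for some $k$.
\end{enumerate}
The first event has probability at most $Ch\rho^{-\alpha}$. By \eqref{mecke} and \eqref{unfold}, the second has probability at most $e(\rho)$. By \eqref{mecke} and \eqref{hit-upper}, the third has probability at most
\[
C\int_{\text{unsaturated}}\sum_k\frac{\capa(\overline{A^\epsilon}\cap T_k(\bo))}{V(2^{-k})}\,dm^{\otimes n}.
\]
Only finitely many $k$ contribute here. For each of them the integrand is bounded, and it vanishes outside the set $\mathcal X_k^n$, which has finite measure. By dominated convergence and \eqref{unfold}, the limit as $\epsilon\to0$ is at most $Ce(\rho)$. Since $A$ is arbitrary,
\[
\PP_0(\tau_U=0)\le C\big(h\rho^{-\alpha}+e(\rho)\big).
\]
Letting $h\to0$ and then $\rho\to0$, we conclude from Lemma~\ref{lem:regular} that $z_0$ is irregular.

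\smallskip\noindent
\emph{Divergence implies regularity.}
Assume that $W_0=\infty$, and fix $0<\rho\le1$. The functions $W_1,\dots,W_n$ are finite, because once $\omega_1$ is given, only the indices with $2^{-k}\ge s_1$ and the jumps with $s\le1$, $|w|^\alpha\ge s_1$ contribute. Choose $\rho'>0$ so that the integral of $\min\{1,W_1\}$ over $\{\rho'<|w_1|\le\rho\}$, which is finite, is at least $2$. On the ordered tuples with $\rho'<|w_1|\le\rho$ define
\[
\theta(\bo)=\prod_{j=1}^n\frac1{\max\{1,W_j(\omega_1,\dots,\omega_j)\}},
\]
and put $\theta=0$ elsewhere. By \eqref{Wn}, \eqref{Wj} and downward induction on $j$, for $1\le j\le n$ and ordered $\omega_1,\dots,\omega_j$ with $\rho'<|w_1|\le\rho$,
\begin{equation}\label{partial}
\int\theta\sum_kc_k\,dm(\omega_{j+1})\cdots dm(\omega_n)=\frac{\min\{1,W_j\}}{\prod_{1\le i<j}\max\{1,W_i\}}\le1.
\end{equation}
The case $j=1$ shows that, if $\mathcal K$ is either the set of even or the set of odd indices, suitably chosen, then
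\[
1\le\Sigma:=\sum_{k\in\mathcal K}\int\theta c_k\,dm^{\otimes n}<\infty.
\]

For $k\in\mathcal K$ we define a random variable $N_k\in[0,1]$ as follows. If $\cN\cap\mathcal X_k$ consists of exactly $n$ jumps $\bo$, and $Z$ hits $T_k(\bo)\setminus U$, put $N_k=\theta(\bo)$. Otherwise put $N_k=0$. Let $N=\sum_{k\in\mathcal K}N_k$. By \eqref{mecke}, Lemma~\ref{lem:selection}(b) and \eqref{hit-upper},
\begin{equation}\label{first}
c\,\Sigma\le\EE_0N\le C\,\Sigma.
\end{equation}

To estimate the second moment, let $k\ge l+2$ and suppose that $N_kN_l>0$. Let $\bo$ and $\bo'$ be the tuples $\cN\cap\mathcal X_k$ and $\cN\cap\mathcal X_l$. A jump of $\bo$ belongs to $\bo'$ exactly when $|w|^\alpha\ge2^{-l-1}$. Therefore \emph{the common jumps form an initial segment} $\omega_1,\dots,\omega_j$ of $\bo$, with $0\le j\le n$. They can be placed within $\bo'$ in $\binom nj$ ways. The other jumps of $\bo'$ do not belong to $\mathcal X_k$, and so they occur after time $2^{-k}$.

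For each $j$ and each placement, we apply \eqref{mecke} to these $2n-j$ distinct jumps. After they are added, the path is a fixed translate of $Y$ at the times of $T_k(\bo)$, and another fixed translate of $Y$ at the times of $T_l(\bo')$. By the Markov property at time $2^{-k}\le2^{-l-2}$ and two applications of \eqref{hit-upper}, the probability of both hits is at most $Cc_k(\bo)c_l(\bo')$. It remains to integrate
\[
\theta(\bo)c_k(\bo)\,\theta(\bo')c_l(\bo')
\]
and to sum over $k$ and $l$. For $j=0$ the result is at most $\Sigma^2$. For $j\ge1$ we first sum over $k$ and integrate over $\omega_{j+1},\dots,\omega_n$, which by \eqref{partial} gives at most $1$. The remaining sum and integral give at most $\Sigma$. Since $N_k^2\le N_k$ and $\Sigma\ge1$, we obtain
\[
\EE_0N^2\le\EE_0N+C(\Sigma^2+2^n\Sigma)\le C'\Sigma^2.
\]
By \eqref{first} and the Cauchy--Schwarz inequality, $\PP_0(N>0)\ge c$, with $c$ independent of $\rho$. If $N>0$, the process visits $U^c$ at a positive time not exceeding $\rho^\alpha$. Letting $\rho\to0$, we find $\PP_0(\tau_U=0)\ge c$, and $z_0$ is regular by Lemma~\ref{lem:regular}.
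\end{proof}

\begin{remark}
For \eqref{kinetic}, and for its versions with a measurable coefficient, two jumps can be used instead of $n=2d$ in Theorems~\ref{thm:wiener} and~\ref{thm:kernel}. Indeed, let $\pi$ be the image of $(1+|w|)^{-d-\alpha}dw\,ds$, $0<s<1$, under $(s,w)\mapsto(w,sw)$. Any three vectors $(1,s_i)\in\R^2$ are dependent, and the substitution in Lemma~\ref{lem:njumps}, with $\varrho_i\in\R^d$, gives $\pi^{*3}\le C\pi^{*2}$. Also $\pi^{*2}\ge c(1+|y|)^{-2(d+\alpha)}dy$. With these two facts Lemma~\ref{lem:convolution} holds with $\Pi^{*2}$ on the right, and the remaining arguments do not depend on the number of jumps. The criterion is then a double integral in every dimension.
\end{remark}

\end{document}
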